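\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Hom{\mathrm{Hom}}
\def\KL{\mathrm{KL}}
\def\ch{\operatorname{ch}}
\def\rk{\operatorname{rk}}
\def\gr{\operatorname{gr}}
\def\Sym{\mathrm{Sym}}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\VV{\mathbb{V}}
\def\g{\mathfrak{g}}
\def\gh{\widehat{\mathfrak{g}}}
\def\cC{\mathcal{C}}
\def\cY{\mathcal{Y}}

\title{Quantum Hamiltonian reduction is a braided tensor functor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that quantum Hamiltonian reduction commutes with fusion products. Let $\g$ be a simple Lie algebra or a basic classical Lie superalgebra, $f$ any even nilpotent element, and $k$ any non-critical level. For all modules $M$ and $N$ in the Kazhdan-Lusztig category $\KL_k(\g)$, we show that $H_f(M\boxtimes N)$ is the fusion product of the $W^k(\g,f)$-modules $H_f(M)$ and $H_f(N)$. For Lie algebras it follows that $H_f$ is a braided tensor functor at every non-critical level. It is fully faithful at irrational levels, and at negative rational shifted levels whenever $\KL_k(\g)$ is rigid. Thus Kazhdan-Lusztig correspondences for $\g$ pass to all of its $W$-algebras, and the same holds for $\mathfrak{osp}_{1|2n}$ at irrational levels. Such a result was previously known for simply-laced Lie algebras at irrational levels.
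\end{abstract}

\tableofcontents

\section{Introduction}

A Kazhdan-Lusztig correspondence identifies a braided tensor category of modules for a vertex operator algebra with a category of modules for a quantum group. The model is the theorem of \cite{KL} for affine Lie algebras, and Creutzig, McRae, and Yang \cite{CMY} recently proved one for $\mathfrak{osp}_{1|2n}$ at irrational levels. One of the extensions that they single out is to affine $W$-algebras. The $W$-algebra $W^k(\g,f)$ is obtained from the affine vertex algebra $V_k(\g)$ by the quantum Hamiltonian reduction $H_f$, so the underlying question is whether $H_f$ respects fusion products. The following results point to a positive answer:
\begin{enumerate}
\item At admissible levels, fusion rules of rational $W$-algebras have been compared with affine ones using modular transformations \cite{FKW,AE} and, for simply-laced $\g$, using coset constructions \cite{ACF}.
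\item For $\mathfrak{sl}_2$ at admissible levels, a universal property yields a braided tensor functor from the Kazhdan-Lusztig category to Virasoro modules, which serves as a categorical counterpart of reduction \cite{MY}.
\item For simply-laced $\g$, any $f$, and irrational $k$, Creutzig, Dhillon, and Nakatsuka \cite{CDN} proved that $H_f$ is a braided tensor equivalence onto its image. They leave types $B$, $C$, and $\mathfrak{osp}_{1|2n}$ to future work.
\item For finite $W$-algebras, reduction of Harish-Chandra bimodules is a tensor functor \cite{Lo}.
\end{enumerate}
The first three depend on features of the type or of the level; for instance, \cite{CDN} uses the coset realization of simply-laced principal $W$-algebras. Here we answer the question for all $\g$, $f$, and non-critical $k$ by one argument.

\subsection{The main result}

Let $\g$ be a simple Lie algebra or a basic classical Lie superalgebra, let $f\in\g$ be even and nilpotent, and let $k\neq-h^\vee$. Let $\KL_k(\g)$ be the category of finitely-generated grading-restricted generalized $V_k(\g)$-modules, and let $H_f$ be the zeroth BRST cohomology for the Dynkin grading of $f$. For a full subcategory $\cC\subseteq\KL_k(\g)$, we write $\cC_f$ for the full subcategory of $W^k(\g,f)$-modules isomorphic to some $H_f(M)$ with $M$ in $\cC$. We prove (see Theorems \ref{thm:fusion} and \ref{thm:tensor}):

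\begin{theorem}\label{thm:intro1}
For all $M,N$ in $\KL_k(\g)$, the reduction of the canonical intertwining operator into $M\boxtimes N$ induces an isomorphism
\[
H_f(M)\boxtimes H_f(N)\cong H_f(M\boxtimes N),
\]
where the left side is the fusion product among all lower-bounded generalized $W^k(\g,f)$-modules. If $\cC\subseteq\KL_k(\g)$ is a vertex tensor category, then so is $\cC_f$, and $H_f:\cC\to\cC_f$ is a braided tensor functor. For a Lie algebra $\g$, this applies to $\cC=\KL_k(\g)$ at every non-critical level.
\end{theorem}

The last sentence uses Huang's construction of the tensor structure on $\KL_k(\g)$ \cite{H}. The theorem covers positive rational $k+h^\vee$, where $\KL_k(\g)$ need not be semisimple or rigid. For superalgebras, the isomorphism is unconditional, while the statement about tensor functors takes the tensor structure on the affine side as input.

The proof compares sizes. Call the dimension of the $C_1$-quotient of a module its rank. By an inequality of Nahm and Miyamoto \cite{N,Mi}, the rank of a fusion product is at most the product of the ranks; this has been used to identify Virasoro fusion products, for example in \cite{MS}. We show that reduction takes Weyl-filtered modules to modules of the same rank that are as large as their rank allows. It then remains to prove that a reduced intertwining operator is surjective, and this is the main new step (Proposition \ref{prop:surj}). For it, we identify functionals on the $C_1$-quotient of $H_f(P)$ with Whittaker functionals on $P$, and compare the Ward identities on the two sides. The identification is suggested by Arakawa's description of reduction as restriction to the Slodowy slice \cite{A1}.

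\subsection{Application to Kazhdan-Lusztig correspondences}

Our second result (see Theorems \ref{thm:irrational} and \ref{thm:negative}) says when the tensor functor is an equivalence.

\begin{theorem}\label{thm:intro2}
The functor $H_f:\KL_k(\g)\to\KL_k(\g)_f$ is a braided tensor equivalence in each of the following cases:
\begin{enumerate}
\item $\g$ is a simple Lie algebra and $k\notin\QQ$;
\item $\g$ is a simple Lie algebra, $k+h^\vee\in\QQ_{<0}$, and $\KL_k(\g)$ is rigid.
\end{enumerate}
For a basic classical Lie superalgebra with rational invariant form and $k\notin\QQ$, it is fully faithful on modules with rational weights.
\end{theorem}

So wherever the Kazhdan-Lusztig correspondence holds for a simple Lie algebra at $k+h^\vee\notin\QQ_{\geq0}$ (see \cite{KL,Lu} and the discussion in \cite[Section 5]{CMY}), it holds for all of its $W$-algebras. This includes non-semisimple categories for quantum groups at roots of unity. Combined with \cite{CMY}, the theorem also gives a correspondence for every $W$-superalgebra of $\mathfrak{osp}_{1|2n}$ at irrational level (Corollary \ref{cor:osp}).

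\section{Free modules and their fusion products}\label{sec:free}

All vector spaces are complex superspaces, and $\pm$ denotes a sign determined by parities. Homomorphisms and intertwining operators are even.

Let $V=\CC\mathbf 1\oplus V_+$ be a vertex operator superalgebra, where $V_+=\bigoplus_{n\in\frac12\ZZ_{>0}}V_n$ and $\dim V_n<\infty$. A \emph{module} is always a direct sum of generalized $L_0$-eigenspaces, and the real parts of its weights are bounded below. Characters record the dimensions of these spaces and are compared coefficientwise. Intertwining operators may be logarithmic \cite{HLZ}. The coefficients of an intertwining operator span a submodule, its \emph{image}, and the operator is \emph{surjective} if the image is the whole target. A \emph{fusion product} of $M$ and $N$ is a module $M\boxtimes N$ with an intertwining operator $\cY_\boxtimes$ of type $\binom{M\boxtimes N}{M\,N}$ through which every intertwining operator of type $\binom{X}{M\,N}$ factors uniquely. The operator $\cY_\boxtimes$ is surjective.

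Let $C_1(M)$ be the span of the vectors $a_{(-1)}m$ with $a\in V_+$ and $m\in M$. It contains $a_{(-n)}m$ for all $n\geq1$. Set
\[
\overline M=M/C_1(M),\qquad \rk M=\dim\overline M.
\]
We also use Li's filtration \cite{Li}, in which $F^pM$ is spanned by the vectors $a^1_{(-n_1-1)}\cdots a^r_{(-n_r-1)}m$ with $n_i\geq0$ and $\sum n_i\geq p$. It is finite on each weight space. The space $\gr V$ is a supercommutative algebra with a derivation $\partial$, and $\gr M$ is a $\gr V$-module whose quotient by the augmentation ideal is $\overline M$. By the graded Nakayama lemma, any homogeneous complement of $C_1(M)$ generates $\gr M$. Hence
\begin{equation}\label{eq:char}
\ch M\leq\ch V\cdot\ch\overline M\qquad\text{if }\rk M<\infty.
\end{equation}
We call $M$ \emph{free} if it has finite rank and equality holds. Equivalently, $\gr M$ is a free $\gr V$-module of finite rank.

\begin{lemma}\label{lem:nak}
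\begin{enumerate}
\item A submodule of $M$ that maps onto $\overline M$ is equal to $M$.
\item If $P$ is free and $\rk X\leq\rk P$, then any surjection $X\to P$ is an isomorphism.
\item An extension of free modules is free, and the ranks add.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the quotient $Q$ satisfies $Q=C_1(Q)$, so it is zero because its weights are bounded below. In (2), $\overline X\to\overline P$ is bijective, so $\ch X\leq\ch P$ by \eqref{eq:char}. Part (3) follows from \eqref{eq:char} and the right exactness of $M\mapsto\overline M$.
\end{proof}

Let $\cY$ have type $\binom{X}{M\,N}$. Suppose that a functional $\theta$ on $X$ and an even functional $\varepsilon$ on $V$ satisfy
\begin{equation}\label{eq:eigen}
\theta(a_{(-j-1)}v)=\delta_{j,0}\,\varepsilon(a)\theta(v)\qquad(a\in V,\ v\in X,\ j\geq0).
\end{equation}
Put $\Theta(m,n)=\theta(\cY(m,z)n)$. The iterate and commutator formulas give the Ward identities
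\begin{equation}\label{eq:ward}
\begin{split}
\Theta(a_{(-1)}m,n)&=\varepsilon(a)\Theta(m,n)\pm\sum_{j\geq0}z^{-j-1}\Theta(m,a_{(j)}n),\\
\pm\Theta(m,a_{(-1)}n)&=\varepsilon(a)\Theta(m,n)-\sum_{j\geq0}(-1)^jz^{-j-1}\Theta(a_{(j)}m,n).
\end{split}
\end{equation}

\begin{lemma}\label{lem:ward}
Let $M,N$ have finite rank, and let $\{m_i\}$, $\{n_j\}$ be homogeneous bases of complements of $C_1(M)$, $C_1(N)$. If a bilinear map $\Theta$ satisfies \eqref{eq:ward} for all $a\in V_+$, then every $\Theta(m,n)$ is a combination of the $\Theta(m_i,n_j)$. The coefficients lie in $\CC[z^{\pm1}]$ and depend only on $m$, $n$, and $\varepsilon$.
\end{lemma}
\begin{proof}
For homogeneous vectors, the total weight of the two arguments in each term on the right of \eqref{eq:ward} is smaller than on the left by at least $\frac12$. Use induction on the total weight.
\end{proof}

The definitions of rank and freeness and the two lemmas use only the gradings, so they make sense without a conformal vector. The next result is due to Nahm and Miyamoto \cite{N,Mi}; we recall the proof for our setting.

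\begin{proposition}\label{prop:nahm}
If $M,N$ have finite rank and there is a surjective intertwining operator of type $\binom{X}{M\,N}$, then $\rk X\leq\rk M\cdot\rk N$.
\end{proposition}
\begin{proof}
Any $\theta$ in the graded dual of $\overline X$ satisfies \eqref{eq:eigen} with $\varepsilon(V_+)=0$, and each $\Theta(m_i,n_j)$ is a finite sum of terms $z^r(\log z)^s$. Since $\frac{d}{dz}\Theta(m_i,n_j)=\Theta(L_{-1}m_i,n_j)$, Lemma \ref{lem:ward} shows that these functions solve a linear first-order system of size $\rk M\cdot\rk N$. The system has coefficients in $\CC[z^{\pm1}]$ and is independent of $\theta$. By the same lemma and surjectivity, the solution determines $\theta$.
\end{proof}

\begin{corollary}\label{cor:criterion}
Let $M,N$ have finite rank and let $\cY$ be a surjective intertwining operator of type $\binom{P}{M\,N}$. If $P$ is free of rank $\rk M\cdot\rk N$, then $(P,\cY)$ is a fusion product of $M$ and $N$.
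\end{corollary}
\begin{proof}
Given $\cY'$ of type $\binom{X}{M\,N}$, let $\widetilde X\subseteq P\oplus X$ be the image of $\cY\oplus\cY'$. It maps onto $P$, and $\rk\widetilde X\leq\rk P$ by Proposition \ref{prop:nahm}. By Lemma \ref{lem:nak}(2), $\widetilde X$ is the graph of a homomorphism $\phi:P\to X$, and $\cY'=\phi\circ\cY$. Surjectivity of $\cY$ gives uniqueness.
\end{proof}

\section{Affine Lie superalgebras and their fusion products}\label{sec:affine}

From now on, $\g$ is a finite-dimensional simple Lie superalgebra with reductive even part and a non-degenerate even supersymmetric invariant form $(\cdot|\cdot)$. Its odd part may be zero. We assume $\kappa:=k+h^\vee\neq0$ and give $V_k(\g)$ the Sugawara conformal vector $\omega^{\rm Sug}$. Write $u_{(n)}=ut^n\in\gh$ and $\gh_-=t^{-1}\g[t^{-1}]$. For a finite-dimensional $\g$-module $E$, let $\VV(E)=U(\gh_-)\otimes E$ be the Weyl module of level $k$.

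For a $V_k(\g)$-module, $C_1(M)=\gh_-M$. Thus $M$ is free exactly when it is a free $U(\gh_-)$-module of finite rank. Weyl modules are free. Conversely, if $E$ is a lowest weight space of a free module $M$, then $\VV(E)$ embeds in $M$ with free quotient. So the free modules are those with a finite filtration by Weyl modules. Every object of $\KL_k(\g)$ is generated by a finite-dimensional $\g[t]$-submodule on which $t\g[t]$ is nilpotent, so it is a quotient of a free module. In particular, $\KL_k(\g)$ is the category of modules of finite rank.

The following is the construction of Kazhdan and Lusztig \cite{KL}, which was compared with intertwining operators in \cite{Z}. We include it because we need it at all levels and for superalgebras.

\begin{proposition}\label{prop:affine}
If $M,N$ are free, then $M\boxtimes N$ exists and is free of rank $\rk M\cdot\rk N$. For Weyl modules, $\overline{\VV(E_1)\boxtimes\VV(E_2)}\cong E_1\otimes E_2$ as $\g$-modules.
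\end{proposition}
\begin{proof}
Let $\Gamma=\g\otimes\CC[t^{\pm1},(t-1)^{-1}]$. For $s\in\ZZ$, let $\Gamma_s$ consist of the elements vanishing to order at least $s$ at $\infty$. Expansion at $t=1$ and $t=0$ makes $M\otimes N$ a module for a central extension $\widehat\Gamma\supseteq\gh$. Its cocycle is given by a residue at $\infty$, so it vanishes on $\Gamma_s\times\Gamma_{s'}$ if $s+s'>0$.

The subalgebra $\Gamma_1$ is spanned by the elements $u(t-1)^{-n}$ and $ut^{-n}$ with $n\geq1$. They act as $u_{(-n)}$ on $M$ and on $N$, respectively, up to terms that do not raise the total weight. Passing to the associated graded space shows that $M\otimes N$ is a free $U(\Gamma_1)$-module, on the tensor product of homogeneous complements of $C_1(M)$ and $C_1(N)$.

Let $I$ and $I_-$ be the augmentation ideals of $U(\Gamma_1)$ and $U(\gh_-)$. Since $\g=[\g,\g]$, the lower central series of $\Gamma_1$ is $(\Gamma_s)_{s\geq1}$. Also $\Gamma_1/\Gamma_s=\gh_-/t^{-s}\g[t^{-1}]$. Hence $U(\Gamma_1)/I^s=U(\gh_-)/I_-^s$. Define
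\[
Z_s=\big((M\otimes N)/I^s(M\otimes N)\big)^*,\qquad Z=\bigcup_{s\geq1}Z_s.
\]
Then
\begin{equation}\label{eq:dimZ}
\dim Z_s=\dim\big(U(\gh_-)/I_-^s\big)\cdot\rk M\cdot\rk N.
\end{equation}
For $\gamma\in\Gamma_{-r}$ with $r\geq0$, commuting $\gamma$ to the right gives $\gamma I^{s+r}\subseteq I^sU(\widehat\Gamma)$. So $Z$ is stable under $\widehat\Gamma$. It is a smooth $\gh$-module of level $k$, on which $u_{(n)}$ acts as the negative transpose of $ut^{-n}$.

The subspace $Z_s$ is the annihilator in $Z$ of all products of $s$ positive modes, so it is $L_0$-stable. The positive modes are generated by the $u_{(1)}$, so the weights of $Z_{s+1}/Z_s$ are weights of $Z_1$ shifted by $s$. Thus $Z$ is a $V_k(\g)$-module with finite-dimensional weight spaces. Its contragredient $P$ satisfies $P/I_-^sP=Z_s^*$. By \eqref{eq:dimZ}, $P$ is free of rank $\rk M\cdot\rk N$. For Weyl modules, $\overline P=Z_1^*\cong E_1\otimes E_2$.

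The evaluation map from $M\otimes N$ to the algebraic completion $Z^*$ of $P$ is $\widehat\Gamma$-equivariant. This is the Jacobi identity of a $P(1)$-intertwining map for the currents, and it implies the identity for all of $V_k(\g)$ \cite[Theorem 9.3.3]{FB}. So the map is the value at $z=1$ of an intertwining operator $\cY$ \cite[Part III, Proposition 4.8]{HLZ}. No non-zero element of $Z$ vanishes on $M\otimes N$, so $\cY$ is surjective. Now apply Corollary \ref{cor:criterion}.
\end{proof}

For general $M,N$ in $\KL_k(\g)$, write $M=\widetilde M/K$ and $N=\widetilde N/L$ with $\widetilde M,\widetilde N$ free. By the universal property, $M\boxtimes N$ is the quotient of $\widetilde M\boxtimes\widetilde N$ by the coefficients of $\cY_\boxtimes(K,z)\widetilde N$ and $\cY_\boxtimes(\widetilde M,z)L$. Since $K$ and $L$ are sums of images of free modules, there is an exact sequence
\begin{equation}\label{eq:pres}
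\bigoplus_iM_i\boxtimes\widetilde N\ \oplus\ \bigoplus_j\widetilde M\boxtimes N_j\longrightarrow\widetilde M\boxtimes\widetilde N\longrightarrow M\boxtimes N\longrightarrow0,
\end{equation}
given by families of maps $M_i\to K$ and $N_j\to L$ from free modules. In particular $\KL_k(\g)$ is closed under $\boxtimes$, and $\boxtimes$ is right exact.

\section{$W$-algebras and the reduction of modules}\label{sec:W}

\subsection{The BRST complex}

Choose an $\mathfrak{sl}_2$-triple $(e,2x,f)$ in the even part of $\g$, and let $\g=\bigoplus_{j\in\frac12\ZZ}\g_j$ be the grading by $\operatorname{ad}x$. Then $f\in\g_{-1}$ and the centralizer $\g^f$ lies in $\g_{\leq0}$. Let $\{u_\alpha\}$ be a homogeneous basis of $\g_{>0}$, with $u_\alpha\in\g_{j_\alpha}$. We recall the following from \cite{KRW} and \cite[Sections 1--4]{KW}.

The ghost vertex superalgebra $\mathsf F$ is generated by charged free fields $\varphi_\alpha,\varphi^\alpha$ of ghost numbers $-1,1$, and by neutral free fields $\Phi_\alpha$ for $j_\alpha=\frac12$. For a smooth $\gh$-module $M$ of level $k$, set $C(M)=M\otimes\mathsf F$. It is a module for $C=C(V_k(\g))$. The differential $d$ is the zero mode of a field
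\begin{equation}\label{eq:d}
\sum_\alpha\pm u_\alpha\varphi^\alpha+\sum_{\alpha,\beta,\gamma}c_{\alpha\beta}^\gamma\,\varphi_\gamma\varphi^\alpha\varphi^\beta+\sum_{j_\alpha=1/2}\varphi^\alpha\Phi_\alpha+\sum_\alpha(f|u_\alpha)\varphi^\alpha
\end{equation}
with certain constants $c_{\alpha\beta}^\gamma$. Let $H^i(M)$ be the cohomology in ghost number $i$. We abbreviate $H=H_f=H^0$ and $W=W^k(\g,f)=H(V_k(\g))$.

The conformal vector of $W$ is the class of $\omega=\omega^{\rm Sug}+\partial x+\omega^{\rm gh}$, where $\omega^{\rm gh}$ is quadratic in the ghosts and their derivatives. On $C(M)$, \emph{weight} refers to $\omega$. The weights of $u\in\g_j$, $\varphi_\alpha$, $\varphi^\alpha$, $\Phi_\alpha$ are $1-j$, $1-j_\alpha$, $j_\alpha$, $\frac12$, and $d$ preserves weights. We also need a second grading of $\mathsf F$, by \emph{degree}, in which $\varphi_\alpha,\varphi^\alpha,\Phi_\alpha$ have degrees $1,0,\frac12$ and $\partial$ has degree $1$.

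There are currents $J^u=u+(\text{terms }\varphi_\alpha\varphi^\beta)$, of the same weight as $u$, with the following properties.
\begin{enumerate}
\item[(B1)] $d\varphi_\alpha=J^{u_\alpha}+(f|u_\alpha)\pm\Phi_\alpha$, where the last term occurs only for $j_\alpha=\frac12$. The modes $(\varphi_\alpha)_{(-n)}$ and $(d\varphi_\alpha)_{(-n)}$ with $n\geq1$ span a Lie superalgebra $\mathfrak a$.
\item[(B2)] The fields $J^u$ for $u\in\g_{\leq0}$, $\Phi_\alpha$, and $\varphi^\alpha$ have linear operator products and freely generate a $d$-stable vertex subalgebra $C^-$. Modulo derivatives and normally ordered products of these fields,
\[
dJ^u\equiv\pm\sum_\beta([f,u]|u_\beta)\varphi^\beta,\qquad d\Phi_\alpha\equiv\pm\sum_\beta([f,u_\alpha]|u_\beta)\varphi^\beta,\qquad d\varphi^\alpha\equiv0.
\]
\end{enumerate}
Unlike those of $C$, all generators of $C^-$ have positive weight.

\subsection{Reduction of free modules}

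Let $M=\VV(E)$, and let $C^-(M)\subseteq C(M)$ be the $C^-$-submodule generated by $E=E\otimes\mathbf 1$. The non-negative modes of the generators of $C^-$ kill $E$, except that $J^u_{(0)}$ acts as $u$. By the PBW theorem, $C^-(M)$ is a free $C^-$-module with $\overline{C^-(M)}=E$. It is a subcomplex, because
\begin{equation}\label{eq:dv}
dv=\sum_\alpha\pm\varphi^\alpha_{(-1)}u_\alpha v\qquad(v\in E).
\end{equation}
The next proposition is proved by the method of \cite[Sections 4 and 6]{KW}.

\begin{proposition}\label{prop:weyl}
Let $M=\VV(E)$.
\begin{enumerate}
\item $H^i(M)=0$ for $i\neq0$, and $H(M)$ is the space of cocycles of ghost number $0$ in $C^-(M)$. In particular $W\subseteq C^-$, so Section \ref{sec:free} applies to $W$.
\item $H(M)$ is a free $W$-module, and $\overline{H(M)}\to\overline{C^-(M)}=E$ is bijective.
\item Under this identification, $L_0$ acts as $L_0^{\rm Sug}-x$. For each $u\in\g^f$ there is $a^u\in W$, independent of $E$, such that $a^u_{(0)}$ acts as $u$.
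\end{enumerate}
\end{proposition}
\begin{proof}
The fields $\varphi_\alpha$, $d\varphi_\alpha$, and the generators of $C^-$ are obtained from the original generators of $C$ by a triangular substitution. By the PBW theorem, the action map $U(\mathfrak a)\otimes C^-(M)\to C(M)$ is an isomorphism of complexes. The complex $\mathfrak a$ is acyclic, so $U(\mathfrak a)$ has cohomology $\CC$. Thus $C^-(M)\to C(M)$ is a quasi-isomorphism. The ghost numbers in $C^-(M)$ are non-negative, and its weight spaces are finite-dimensional.

The differential preserves Li's filtration. We have $\gr C^-(M)=S\otimes E$, where $S=\gr C^-$ is the symmetric superalgebra on the generators of $C^-$ and their derivatives. Filter this complex further by powers of the augmentation ideal of $S$. By \eqref{eq:dv} and (B2), the resulting differential is $\delta\otimes1$, where $\delta$ is a derivation commuting with $\partial$. Up to signs, $\delta$ is given on generators by
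\[
\operatorname{ad}f:\ \g_{\leq0}\oplus\g_{1/2}\longrightarrow\g_{<0}\cong\g_{>0}^*.
\]
This map is onto and has kernel $\g^f$. Hence the cohomology of $\delta\otimes1$ is $\Sym(\g^f[\partial])\otimes E$, in ghost number $0$. Both filtrations are finite on each weight space, so both spectral sequences converge and degenerate. This proves (1), and shows that the leading terms of the elements of $H(M)$ span $\Sym(\g^f[\partial])\otimes E$.

In particular, each homogeneous $v\in E$ lifts to a homogeneous cocycle $\tilde v\equiv v$ modulo $C_1(C^-(M))$. Taking $E=\CC$, each homogeneous $u\in\g^f$ gives a homogeneous $a^u\in W$ congruent to $J^u$ modulo products and derivatives. Let $u$ and $v$ run over bases. By comparing leading terms, the ordered PBW monomials in the modes $a^u_{(-n)}$, $n\geq1$, applied to the $\tilde v$ form a basis of $H(M)$. So $\rk H(M)\leq\dim E$ and $\ch H(M)=\ch W\cdot\ch E$. Since $\overline{H(M)}$ maps onto $E$, part (2) follows.

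The formula for $L_0$ is clear. The mode $a^u_{(0)}$ preserves $C_1$, because $a^u$ has weight at least $1$. Derivatives have vanishing zero modes, and
\begin{equation}\label{eq:zero}
(b_{(-1)}b')_{(0)}=\sum_{j\geq0}\big(b_{(-j-1)}b'_{(j)}\pm b'_{(-j-1)}b_{(j)}\big).
\end{equation}
For $b,b'\in C^-$ of positive weight, this operator maps $C^-(M)$ into $C_1(C^-(M))$. So $a^u_{(0)}$ acts on $E$ as $J^u_{(0)}=u$.
\end{proof}

Weyl filtrations, long exact sequences, and Lemma \ref{lem:nak}(3) now give:

\begin{corollary}\label{cor:free}
If $M$ is a free $V_k(\g)$-module, then $H^i(M)=0$ for $i\neq0$, and $H(M)$ is a free $W$-module with $\rk H(M)=\rk M$.
\end{corollary}

For Lie algebras, $H$ is exact on $\KL_k(\g)$ \cite{FG,A1}. We only need right exactness, which has a short proof that includes superalgebras.

\begin{proposition}\label{prop:rex}
If $M$ is a union of modules in $\KL_k(\g)$, then $H^i(M)=0$ for $i>0$. Hence $H$ is right exact on such modules.
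\end{proposition}
\begin{proof}
Cohomology commutes with directed unions. So it suffices to treat $\gh$-modules $M=\bigoplus_{n\in\ZZ_{\geq0}}M(n)$ with $\dim M(n)<\infty$ and $u_{(m)}M(n)\subseteq M(n-m)$, since each object of $\KL_k(\g)$ has such a grading. Combine it with the degree on $\mathsf F$. The four terms of \eqref{eq:d} change this degree by $0,0,-\frac12,-1$, so $d$ does not raise it.

Let $\widetilde M=U(\gh_-)\otimes M$ be induced from the $\g[t]$-module $M$. It is a union of free modules, so $H^i(\widetilde M)=0$ for $i\neq0$. The kernel $K$ of $\widetilde M\to M$ is again a graded module of the kind above, and its lowest degree is larger than that of $M$. For $i>0$, the connecting map $H^i(M)\to H^{i+1}(K)$ is injective. It takes a class represented in degrees $\leq w$ to a class represented in degrees $\leq w$. After more than $w$ repetitions, we reach a complex that vanishes in degrees $\leq w$. So the original class was zero.
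\end{proof}

In particular, $H(M)$ is a $W$-module of finite rank for every $M$ in $\KL_k(\g)$.

\subsection{Whittaker functionals}

Let $\psi$ be the character of $\gh_-$ given by $\psi(u_{(-n)})=-\delta_{n,1}(f|u)$. For a $V_k(\g)$-module $P$, define
\[
\mathrm{Wh}(P)=\{\theta\in P^*\mid\theta(yp)=\psi(y)\theta(p)\text{ for }y\in\gh_-,\ p\in P\}.
\]
Here $P^*$ is the full dual. If $P$ is free, then $\dim\mathrm{Wh}(P)=\rk P$. For $\theta\in\mathrm{Wh}(P)$, let $\hat\theta$ be the functional $\theta\otimes\mathbf 1^*$ on $C(P)$, where $\mathbf 1^*$ takes the coefficient of the vacuum in the PBW basis of $\mathsf F$. Applying this to $V_k(\g)$, we get a unique functional $\varepsilon$ on $C$ of this form with $\varepsilon(\mathbf 1)=1$. It vanishes on vectors of non-zero weight, because $\psi$ is supported on the modes $u_{(-1)}$ with $u\in\g_1$, which have weight $0$.

\begin{lemma}\label{lem:whit}
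Let $\theta\in\mathrm{Wh}(P)$.
\begin{enumerate}
\item $\hat\theta$ and $\varepsilon$ satisfy \eqref{eq:eigen} for all $a\in C$.
\item $\hat\theta\circ d=0$, and $\hat\theta$ induces a functional on $\overline{H(P)}$.
\item If $P=\VV(E)$, then $L_{-1}$ acts on $\overline{H(P)}=E$ as $-f/\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds for the generators by definition. If it holds for $b$ and $b'$, then the iterate formula gives $\hat\theta\circ(b_{(-m)}b')_{(-n)}=\delta_{m,1}\delta_{n,1}\varepsilon(b)\varepsilon(b')\hat\theta$ for $m,n\geq1$. This proves (1) by induction.

For (2), $\hat\theta$ is supported in ghost number $0$. A vector of ghost number $-1$ is a sum of vectors $(\varphi_\alpha)_{(-n)}c$ with $n\geq1$, and
\[
d(\varphi_\alpha)_{(-n)}c=(d\varphi_\alpha)_{(-n)}c\pm(\varphi_\alpha)_{(-n)}dc.
\]
We have $\varepsilon(\varphi_\alpha)=0$, and $\varepsilon(d\varphi_\alpha)=0$ by (B1) and the choice of $\psi$. So $\hat\theta\circ d=0$ by (1). Elements of $W_+$ have positive weight, so $\hat\theta$ kills $C_1(H(P))$ by (1) again.

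For (3), restriction identifies $\mathrm{Wh}(P)$ with $E^*$. Since $\hat\theta$ kills $C_1(C^-(P))$, the functional it induces on $\overline{H(P)}=E$ is $\theta|_E$. Apply (1) and \eqref{eq:zero} to $\omega$. Only the Sugawara term contributes, and we get $\hat\theta\circ L_{-1}=-\kappa^{-1}\hat\theta\circ f_{(0)}$. Since $(f|[f,u])=0$, the functional $\theta\circ f_{(0)}$ lies in $\mathrm{Wh}(P)$, and (3) follows.
\end{proof}

\section{Reduction of fusion products}\label{sec:main}

Let $\cY$ be an intertwining operator of type $\binom{P}{M\,N}$ in $\KL_k(\g)$. Its tensor product $\widehat\cY$ with the vertex operator of $\mathsf F$ satisfies the Jacobi identity for $C$ and the $L_{-1}$-derivative property for $\omega$. Since $d$ is a zero mode, it acts as a derivation of $\widehat\cY$. So $\widehat\cY$ induces an intertwining operator $H(\cY)$ of type $\binom{H(P)}{H(M)\,H(N)}$, naturally in $M$, $N$, and $P$.

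\begin{proposition}\label{prop:surj}
If $M,N$ are free, then $H(\cY_\boxtimes)$ is surjective onto $H(M\boxtimes N)$.
\end{proposition}
\begin{proof}
First let $M=\VV(E_1)$ and $N=\VV(E_2)$. Put $P=M\boxtimes N$, and let $X\subseteq H(P)$ be the image of $H(\cY_\boxtimes)$. We claim that if $\theta\in\mathrm{Wh}(P)$ and $\hat\theta$ vanishes on $X$, then $\theta=0$. Set
\[
\Theta(c_1,c_2)=\hat\theta\big(\widehat\cY_\boxtimes(c_1,z)c_2\big)\qquad(c_1\in C(M),\ c_2\in C(N)).
\]
By Lemma \ref{lem:whit}(1), $\Theta$ satisfies \eqref{eq:ward} for all $a\in C$. We apply Lemma \ref{lem:ward} twice, to two different subalgebras of $C$.

First take $C^-$, graded by weight, and its modules $C^-(M)$ and $C^-(N)$. By Proposition \ref{prop:weyl}(2), their $C_1$-subspaces have homogeneous complements consisting of cocycles of ghost number $0$. On pairs of such cocycles $\Theta$ vanishes by assumption. So $\Theta$ vanishes on $C^-(M)\times C^-(N)$, and in particular on $E_1\times E_2$.

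Next take $V_k(\g)$, with its Sugawara grading, and its modules $M$ and $N$. Now $E_1$ and $E_2$ are complements of the $C_1$-subspaces, so $\Theta$ vanishes on $M\times N$. There $\Theta(m,n)=\theta(\cY_\boxtimes(m,z)n)$. Since $\cY_\boxtimes$ is surjective, $\theta=0$, as claimed.

The claim shows that the map $\mathrm{Wh}(P)\to\overline{H(P)}^{\,*}$ of Lemma \ref{lem:whit}(2) is injective. Both sides have dimension $\rk P$, by Proposition \ref{prop:affine} and Corollary \ref{cor:free}, so it is bijective. By the claim again, no non-zero functional on $\overline{H(P)}$ vanishes on $X$. Thus $X=H(P)$ by Lemma \ref{lem:nak}(1).

In general, use induction on the lengths of Weyl filtrations. If $0\to M_1\to M\to M_2\to0$ is an exact sequence of free modules, then
\[
H(M_1\boxtimes N)\longrightarrow H(M\boxtimes N)\longrightarrow H(M_2\boxtimes N)\longrightarrow0
\]
is exact and $H(M)\to H(M_2)$ is onto, by Proposition \ref{prop:rex}. By induction, the image of $H(\cY_\boxtimes)$ contains the image of the first term and maps onto the third, so it is the whole middle term. The same argument applies to $N$.
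\end{proof}

\begin{theorem}\label{thm:fusion}
For all $M,N$ in $\KL_k(\g)$, the pair $(H(M\boxtimes N),H(\cY_\boxtimes))$ is a fusion product of the $W$-modules $H(M)$ and $H(N)$.
\end{theorem}
\begin{proof}
If $M,N$ are free, then by Proposition \ref{prop:affine} and Corollary \ref{cor:free}, $H(M\boxtimes N)$ is free of rank
\[
\rk M\cdot\rk N=\rk H(M)\cdot\rk H(N).
\]
So the theorem follows from Proposition \ref{prop:surj} and Corollary \ref{cor:criterion}.

In general, choose a presentation \eqref{eq:pres}. By Proposition \ref{prop:rex}, it stays exact after applying $H$, and the maps $H(\widetilde M)\to H(M)$ and $H(\widetilde N)\to H(N)$ are onto. Let $\cY'$ have type $\binom{X}{H(M)\,H(N)}$. By the free case, its pullback to $H(\widetilde M)\otimes H(\widetilde N)$ factors through a unique $\phi:H(\widetilde M\boxtimes\widetilde N)\to X$. The further pullback to $H(M_i)\otimes H(\widetilde N)$ is zero, because $M_i\to M$ is zero. By the free case again, $\phi$ vanishes on the image of $H(M_i\boxtimes\widetilde N)$, and likewise on that of $H(\widetilde M\boxtimes N_j)$. So $\phi$ descends to $H(M\boxtimes N)$, and $\cY'=\phi\circ H(\cY_\boxtimes)$. It is unique because its pullback to $H(\widetilde M\boxtimes\widetilde N)$ is.
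\end{proof}

We turn to the tensor structure. Define $\Omega(\cY)(n,z)m=\pm e^{zL_{-1}}\cY(m,e^{\pi i}z)n$. By a \emph{vertex tensor category} we mean a full additive subcategory of grading-restricted modules that contains the vertex algebra, is closed under fusion products, and is a braided monoidal category with the following structure maps. The unit isomorphisms and the braiding satisfy
\begin{equation}\label{eq:unit}
l_M\circ\cY_\boxtimes=Y_M,\qquad r_M\circ\cY_\boxtimes=\Omega(Y_M),\qquad c_{M,N}\circ\cY_\boxtimes=\Omega(\cY_\boxtimes).
\end{equation}
The associativity isomorphism $\mathcal A:M_1\boxtimes(M_2\boxtimes M_3)\to P=(M_1\boxtimes M_2)\boxtimes M_3$ satisfies
\begin{equation}\label{eq:assoc}
\langle w',\mathcal A\,\cY_\boxtimes(m_1,z_1)\cY_\boxtimes(m_2,z_2)m_3\rangle
=\langle w',\cY_\boxtimes(\cY_\boxtimes(m_1,z_1-z_2)m_2,z_2)m_3\rangle
\end{equation}
for $w'$ in the graded dual $P'$ and real $z_1>z_2>z_1-z_2>0$. Here logarithms are real and both series converge absolutely.

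These are the structure maps of \cite{HLZ}; see \cite[Section 3.3]{CKM}. The formulas determine them, by surjectivity of $\cY_\boxtimes$ and uniqueness of series expansions. Huang \cite{H} proved that the $C_1$-cofinite grading-restricted generalized modules for a vertex operator algebra form a vertex tensor category. In particular $\KL_k(\g)$ is one whenever $\g$ is a Lie algebra.

\begin{theorem}\label{thm:tensor}
If $\cC\subseteq\KL_k(\g)$ is a vertex tensor category, then so is $\cC_f$, and the isomorphisms of Theorem \ref{thm:fusion} make $H:\cC\to\cC_f$ a braided tensor functor.
\end{theorem}
\begin{proof}
Use $(H(M\boxtimes N),H(\cY_\boxtimes))$ as the fusion product of $H(M)$ and $H(N)$. We show that $H(l)$, $H(r)$, $H(c)$, and $H(\mathcal A)$ satisfy \eqref{eq:unit} and \eqref{eq:assoc}. This suffices: naturality with respect to all $W$-module maps follows because the formulas determine the structure maps, and the coherence diagrams are the images under $H$ of those in $\cC$.

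Clearly $H(Y_M)=Y_{H(M)}$. Skew-symmetry in $\mathsf F$ gives $H(\Omega(\cY))=\Omega(H(\cY))$. This proves \eqref{eq:unit}.

For \eqref{eq:assoc}, choose cocycles $c_i$ representing given classes in $H(M_i)$. Extend a homogeneous $w'\in H(P)'$ from the cocycles to a functional $\tilde w$ on $C(P)$, supported in a single weight and in ghost number $0$. As formal series, the two sides of \eqref{eq:assoc} for $W$ equal the corresponding series formed from $\widehat\cY_\boxtimes$, the $c_i$, and $\tilde w$.

The weight spaces of $C(P)$ can be infinite-dimensional, so one more observation is needed. Grade $C(P)$ by \emph{charge}, which is the eigenvalue of $x_{(0)}$ on $P$ and is $j_\alpha,-j_\alpha,0$ for $\varphi_\alpha,\varphi^\alpha,\Phi_\alpha$. Weight plus charge equals Sugawara weight plus degree in $\mathsf F$. So the subspace with given weight, charge, and ghost number is finite-dimensional. Charge is additive under $\widehat\cY_\boxtimes$, so only finitely many charges occur in the two series. We may therefore replace $\tilde w$ by a finite sum of tensor products of elements of $P'$ with coordinate functionals on $\mathsf F$.

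Each side is now a finite sum of products of two series. One is the corresponding side of \eqref{eq:assoc} for $\cC$. The other is an expansion of a correlation function of $\mathsf F$, which is the same rational function on both sides. All these series converge absolutely in the given region, and \eqref{eq:assoc} for $W$ follows.
\end{proof}

Because the structure maps are determined by \eqref{eq:unit} and \eqref{eq:assoc}, $H$ is also a braided tensor functor into any vertex tensor category of $W$-modules containing $\cC_f$. We record two consequences for fusion rules. For a Lie algebra $\g$, let $E_\lambda$ be the simple module of dominant integral highest weight $\lambda$, and let $L_k(\lambda)$ be the simple quotient of $\VV(E_\lambda)$.

\begin{corollary}\label{cor:rules}
Let $\g$ be a simple Lie algebra of any type.
\begin{enumerate}
\item At every non-critical level, $H(\VV(E_\lambda))\boxtimes H(\VV(E_\mu))$ has a filtration with quotients $H(\VV(E_\nu))$, where $\nu$ occurs $[E_\lambda\otimes E_\mu:E_\nu]$ times.
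\item If $k$ is admissible and $L_k(\lambda),L_k(\mu)$ are modules for the simple affine vertex algebra, with fusion rules $N_{\lambda\mu}^\nu$, then
\[
H(L_k(\lambda))\boxtimes H(L_k(\mu))\cong\bigoplus_\nu N_{\lambda\mu}^\nu\,H(L_k(\nu)).
\]
\end{enumerate}
\end{corollary}
\begin{proof}
Part (1) follows from Theorem \ref{thm:fusion}, Proposition \ref{prop:affine}, and Corollary \ref{cor:free}. In (2), the commutator formula shows that the maximal ideal of $V_k(\g)$ acts as zero on $L_k(\lambda)\boxtimes L_k(\mu)$. This module is therefore semisimple by \cite{A2}, with multiplicities $N_{\lambda\mu}^\nu$. Now apply Theorem \ref{thm:fusion}.
\end{proof}

\section{Kazhdan-Lusztig correspondences}\label{sec:KL}

It remains to compute homomorphisms between reduced modules. The tool is the action of $L_{-1}$ found in Lemma \ref{lem:whit}(3).

\begin{lemma}\label{lem:hom}
Suppose that $L_0^{\rm Sug}$ has a single generalized eigenvalue $h$ on $E\subseteq\VV(E)$, and a single generalized eigenvalue $h'$ on $E'\subseteq\VV(E')$. Then
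\[
\Hom_W\big(H(\VV(E)),H(\VV(E'))\big)=0\quad\text{unless}\quad h-h'\in\tfrac12\ZZ_{\geq0}.
\]
If $h=h'$, then $H$ identifies this space with $\Hom_\g(E,E')$.
\end{lemma}
\begin{proof}
Let $B=\gr W$, with augmentation ideal $B_+$. By Proposition \ref{prop:weyl}, the associated graded modules of the source and target are $B\otimes E$ and $B\otimes E'$. The operator $L_{-1}$ preserves Li's filtration. It acts $B$-linearly on these modules, since $[L_{-1},a_{(-n)}]=na_{(-n-1)}$. Modulo $B_+$ it acts as $-f/\kappa$.

Let $\phi\neq0$ be a homomorphism. Take $p$ maximal such that its image lies in $F^p$. Then $\phi$ induces a non-zero $B$-linear map $B\otimes E\to B\otimes E'$ that raises the filtration degree by $p$. Take $r$ maximal such that the image of this map lies in $B_+^r\otimes E'$. We obtain a non-zero map
\[
E\longrightarrow(B_+^r/B_+^{r+1})\otimes E'
\]
that preserves weights and intertwines $f$ with $1\otimes f$. Choose a non-zero component $\gamma:E\to E'$ along a basis vector of $B_+^r/B_+^{r+1}$, of weight $w\geq0$. Then $\gamma$ commutes with $f$, and by Proposition \ref{prop:weyl}(3) it has $\operatorname{ad}x$-eigenvalue $w+h'-h$. In a finite-dimensional $\mathfrak{sl}_2$-module, the eigenvalues of $x$ on the kernel of $f$ lie in $-\frac12\ZZ_{\geq0}$. Hence $h-h'\in w+\frac12\ZZ_{\geq0}$.

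If $h=h'$, then $w=0$, which forces $r=p=0$. So in this case $\phi$ is determined by the induced map $\bar\phi:E\to E'$ of $C_1$-quotients. By Proposition \ref{prop:weyl}(3), $\bar\phi$ commutes with $x$ and with $\g^f$. Since it commutes with $x$ and $f$, it commutes with $e$. As $e$ and $\g^f$ generate $\g$, the map $\bar\phi$ is $\g$-linear. The homomorphism $H(\VV(\bar\phi))$ also induces $\bar\phi$, so it equals $\phi$. The same identity shows that $\gamma\mapsto H(\VV(\gamma))$ is injective.
\end{proof}

\subsection{Irrational levels}

Normalize the invariant form to be rational on the roots. This is always possible, except that for $D(2,1;\alpha)$ it requires $\alpha\in\QQ$. Let $\KL_k(\g)^{\rm rat}$ consist of the modules whose generalized weights for a Cartan subalgebra lie in the rational span of the roots. This subcategory is closed under $\boxtimes$. It is all of $\KL_k(\g)$ if $\g$ is a Lie algebra or $\mathfrak{osp}_{1|2n}$.

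\begin{theorem}\label{thm:irrational}
If $k\notin\QQ$, then $H$ is fully faithful on $\KL_k(\g)^{\rm rat}$. Hence $H:\cC\to\cC_f$ is a braided tensor equivalence for every vertex tensor category $\cC\subseteq\KL_k(\g)^{\rm rat}$.
\end{theorem}
\begin{proof}
The Casimir element has rational eigenvalues $(\lambda|\lambda+2\rho)$ on finite-dimensional modules with rational weights. So the lowest conformal weights of all modules in $\KL_k(\g)^{\rm rat}$, and of their subquotients, lie in $\kappa^{-1}\QQ$. Two such numbers with rational difference are equal.

Any object is a direct sum of modules $M$ whose conformal weights lie in one coset of $\ZZ$. If $E$ is the lowest weight space of such an $M$, then the kernel and cokernel of $\VV(E)\to M$ have no possible lowest weight, so $M\cong\VV(E)$. For two such Weyl modules, the homomorphisms are $\Hom_\g(E,E')$ if $h=h'$. If $h\neq h'$, there are none, and $h-h'\notin\QQ$. Lemma \ref{lem:hom} gives the same answer after reduction. The last assertion follows from Theorem \ref{thm:tensor}.
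\end{proof}

In the notation of \cite{CMY}, the superscripts ev and ns mark the subcategories of even and non-spinorial modules, and $\cC_q$ denotes finite-dimensional weight modules for the quantum (super)group.

\begin{corollary}\label{cor:osp}
Let $k,\ell\notin\QQ$, and suppose that $q=e^{\pi i/(2k+2n+1)}$ and $\zeta=e^{\pi i/2(\ell+2n-1)}$ satisfy $q=-\zeta^2$. For any even nilpotent $f\in\mathfrak{osp}_{1|2n}$ and any nilpotent $f'\in\mathfrak{so}_{2n+1}$, there are braided tensor equivalences
\[
\KL_k^{\rm ev}(\mathfrak{osp}_{1|2n})_f\cong\cC_q^{\rm ev}(\mathfrak{osp}_{1|2n})\cong\cC_\zeta^{\rm ns}(\mathfrak{so}_{2n+1})\cong\KL_\ell^{\rm ns}(\mathfrak{so}_{2n+1})_{f'}
\]
that preserve highest weight labels. In particular, the two outer categories are rigid.
\end{corollary}
\begin{proof}
For $f=f'=0$, this is \cite[Theorem 1.1]{CMY}, where the affine categories carry their vertex tensor structures. Apply Theorem \ref{thm:irrational} at both ends.
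\end{proof}

\subsection{Negative rational levels}

\begin{theorem}\label{thm:negative}
Let $\g$ be a simple Lie algebra and $\kappa\in\QQ_{<0}$. If $\KL_k(\g)$ is rigid, then $H:\KL_k(\g)\to\KL_k(\g)_f$ is a braided tensor equivalence.
\end{theorem}
\begin{proof}
Write $V=V_k(\g)$. Since $H$ is a tensor functor, it preserves duals. So it suffices to show that
\begin{equation}\label{eq:hom1}
H:\Hom(M,V)\longrightarrow\Hom_W(H(M),W)
\end{equation}
is bijective for all $M$. Both sides take cokernels to kernels and direct sums to products. Every $M$ is the cokernel of a map from a direct sum of free modules to a free module, so we may assume that $M$ is free. Let $n_0$ be the multiplicity of the trivial $\g$-module in $\overline M$.

The lowest conformal weight $(\lambda|\lambda+2\rho)/2\kappa$ of $\VV(E_\lambda)$ is negative for $\lambda\neq0$. So $V$ has no singular vectors of positive weight. It is therefore simple and isomorphic to its contragredient. Consequently $\Hom(M,V)=\Hom(V,M')$ is the space of $\g$-invariant functionals on $\overline M$, which has dimension $n_0$. A non-zero map $M\to V$ is onto and stays onto after applying $H$, so \eqref{eq:hom1} is injective.

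On the other hand, $H(M)$ has a filtration with quotients $H(\VV(E_\lambda))$, in which $\lambda=0$ occurs $n_0$ times. By Lemma \ref{lem:hom}, $\Hom_W(H(\VV(E_\lambda)),W)$ is zero for $\lambda\neq0$ and is $\CC$ for $\lambda=0$. So the target of \eqref{eq:hom1} has dimension at most $n_0$.
\end{proof}

\begin{rema}
The rigidity hypothesis holds at every level where $\KL_k(\g)$ is tensor equivalent to the category of finite-dimensional weight modules for Lusztig's quantum group. At positive rational $\kappa$, Theorem \ref{thm:tensor} still holds, but $H$ need not be faithful: for $f\neq0$ it kills the integrable modules. We make no claim at any level about simplicity of the reduced modules.
\end{rema}

\end{document}
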